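\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\renewcommand{\thesubsection}{\arabic{section}.\Alph{subsection}}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corl}[equation]{Corollary}
\newtheorem{conj}[equation]{Conjecture}
\newtheorem{claim}[equation]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem*{assum*}{Assumptions}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\0}{\varnothing}
\newcommand{\defeq}{\coloneqq}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Complexes of Partial Colorings}
\author{Claude}
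\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bj\"orner, Lov\'asz, Vre\'cica, and \v{Z}ivaljevi\'c proved that the proper partial $q$-colorings of the complete graph $K_{\Delta+1}$ form a Cohen--Macaulay complex when $q \geq 2\Delta+1$. We prove that this holds, over the integers, for every graph of maximum degree $\Delta$. The bound is sharp for every $\Delta \geq 1$. In fact, each vertex $v$ may have its own list of $2\deg(v)+1$ colors. The proof realizes the complex, up to homotopy, as a retract of an open subset of $\C^n$ and controls the complement of that set by Morse theory. As applications, we find proper colorings with $(2+o(1))\Delta$ colors that are equitable on every part of an arbitrary vertex partition, and we obtain a topological Tverberg theorem for graphs of maximum degree less than $q/2$.
\end{abstract}

\maketitle

\section{Introduction}

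\subsection{Equitable colorings with many constraints}

All graphs in this paper are finite and simple. We write $V(G)$ and $E(G)$ for the sets of vertices and edges of a graph $G$, and $N_G(v)$ and $\deg_G(v)$ for the neighborhood and the degree of a vertex $v$. A coloring is \textbf{proper} if the ends of each edge receive different colors. A $k$-coloring is \textbf{equitable on} a set $S \subseteq V(G)$ if every color appears either $\lfloor |S|/k\rfloor$ or $\lceil |S|/k\rceil$ times in $S$. The basic result on this notion is the following:

\begin{theo}[Hajnal--Szemer\'edi \cite{HSz}]\label{theo:HSz}
If $G$ has maximum degree $\Delta$ and $k \geq \Delta+1$, then $G$ has a proper $k$-coloring that is equitable on $V(G)$.
\end{theo}

Short proofs were given by Kierstead and Kostochka \cite{KK} and by DeBiasio \cite{DeB}. The case $k = \Delta$, known as the Chen--Lih--Wu conjecture, was recently settled by Choi and Sieniawski \cite{CS}. Our starting point is the Borel version of Theorem~\ref{theo:HSz} due to Bernshteyn and Conley \cite{BC}. They travel through the space of proper colorings by small recolorings until $k-1$ linear constraints on the color classes are satisfied. It is natural to ask how many constraints this space can accommodate.

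The standard test case asks for a coloring that is equitable on every part of a given partition, so that the number of constraints is comparable to $|V(G)|$. A graph is \textbf{strongly $k$-colorable} if, after fewer than $k$ isolated vertices are added to make its order divisible by $k$, every partition of its vertices into sets of size $k$ admits a proper $k$-coloring that is equitable on each part. This notion is due to Alon \cite{Alon} and Fellows \cite{Fellows}.

\begin{conj}[Strong coloring conjecture; see \cite{ABZ}]\label{conj:strong}
Every graph of maximum degree $\Delta \geq 1$ is strongly $2\Delta$-colorable.
\end{conj}

Haxell proved that $3\Delta-1$ colors suffice \cite{Hax1} and later improved this to $(11/4+o(1))\Delta$ \cite{Hax2}. Aharoni, Berger, and Ziv \cite{ABZ} proved the fractional version of Conjecture~\ref{conj:strong}. Lo and Sanhueza-Matamala \cite{LS} obtained the bound $(2+o(1))\Delta$ when $\Delta$ is linear in $|V(G)|$.

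We show that, with $2\Delta+1$ colors, the space of partial colorings has the largest homological connectivity that its dimension allows.

\subsection{The complex of partial colorings}

A \textbf{list assignment} $L$ gives each vertex $v$ a finite set $L(v)$ of colors. We identify a partial $L$-coloring $\sigma$ with the set of pairs $(v,\sigma(v))$. The proper partial $L$-colorings of $G$ are then the faces of a simplicial complex, which we denote by $\K(G,L)$. When all lists are the same set of size $q$, we write $\K(G,q)$. This is the $q$-fold deleted join of the independence complex of $G$.

A complex is \textbf{Cohen--Macaulay over $\Z$} if the link of each face, including the empty face, has no reduced integral homology below its own dimension. By Reisner's criterion \cite{Reisner}, this says that its Stanley--Reisner ring is Cohen--Macaulay over every field.

The complex $\K(K_m,q)$ is the $m \times q$ \textbf{chessboard complex}, and for it the following is known:

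\begin{theo}[Bj\"orner--Lov\'asz--Vre\'cica--\v{Z}ivaljevi\'c \cite{BLVZ}; see also \cite{Ziegler}]\label{theo:BLVZ}
If $q \geq 2\Delta+1$, then $\K(K_{\Delta+1},q)$ is Cohen--Macaulay over $\Z$.
\end{theo}

Other graphs have been studied in connection with Tverberg's theorem. Hell \cite{Hell} treated stars, paths, and cycles. Engstr\"om \cite{Eng} obtained the corresponding connectivity for all graphs with a number of colors quadratic in $\Delta$. Engstr\"om and Nor\'en \cite{EN} conjectured that a linear number of colors suffices for the resulting Tverberg-type theorem, and they proved a relaxed form of this conjecture. Our main result is that the bound in Theorem~\ref{theo:BLVZ} is valid for all graphs, even vertex by vertex:

\begin{theo}\label{theo:main}
Let $G$ be a graph on $n$ vertices and let $L$ be a list assignment such that $|L(v)| \geq 2\deg_G(v)+1$ for all $v \in V(G)$. Then $\K(G,L)$ is Cohen--Macaulay over $\Z$ of dimension $n-1$. In particular,
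\[
\widetilde H_i(\K(G,L);\Z) = 0 \qquad \text{for all } i \neq n-1.
\]
\end{theo}

The bound cannot be lowered. Shareshian and Wachs \cite{SW} showed that the connectivity bounds of \cite{BLVZ} are sharp, and in particular $\widetilde H_{\Delta-1}(\K(K_{\Delta+1},2\Delta);\Z) \neq 0$ for every $\Delta \geq 1$.

Theorem~\ref{theo:main} requires no symmetry between the colors and no arithmetic condition on their number. It also determines the homology completely. Let $P(S)$ be the number of proper $L$-colorings of the induced subgraph $G[S]$. The top homology group of a complex is free, so computing the Euler characteristic gives
\[
\widetilde H_{n-1}(\K(G,L);\Z) \cong \Z^{\beta}, \qquad \text{where } \beta = \sum_{S \subseteq V(G)} (-1)^{n-|S|}P(S).
\]

We deduce Theorem~\ref{theo:main} from a weighted statement.

\begin{defn}\label{defn:ample}
A \textbf{certificate} for $(G,L)$ consists of positive real numbers $\delta(e)$ for $e \in E(G)$ and $\epsilon(v,c)$ for $v \in V(G)$, $c \in L(v)$, such that, with the convention $\epsilon(v,c) = 0$ for $c \notin L(v)$:
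\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} $\delta(uv) > \epsilon(u,c) + \epsilon(v,c)$ for every edge $uv$ and every color $c$; and
\item\label{C2} $\sum_{c \in L(v)} \epsilon(v,c) > \sum_{u \in N_G(v)} \delta(uv)$ for every vertex $v$.
\end{enumerate}
We say that $L$ is \textbf{ample} if such a certificate exists.
\end{defn}

\begin{theo}\label{theo:ample}
If $L$ is an ample list assignment for a graph $G$ on $n$ vertices, then $\K(G,L)$ is Cohen--Macaulay over $\Z$ of dimension $n-1$.
\end{theo}

Let $D_G$ and $A_G$ be the degree and adjacency matrices of $G$. The largest eigenvalue $\kappa(G)$ of $D_G + A_G$ is the \textbf{signless Laplacian spectral radius} of $G$; it is at most twice the maximum degree. Theorem~\ref{theo:ample} has the following special case:

\begin{corl}\label{corl:spectral}
If $G$ has $n$ vertices and $q > \kappa(G)$, then $\K(G,q)$ is Cohen--Macaulay over $\Z$ of dimension $n-1$.
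\end{corl}

Eigenvalue conditions for the vanishing of homology go back to Garland \cite{Garland}, and Aharoni, Berger, and Meshulam \cite{ABM} developed them for flag complexes. Those methods work with real coefficients. The applications below need coefficients in $\F_p$, and our argument is of a different kind. We regard the colors as points of $\C$, let each vertex $v$ have a position $x_v \in \C$, and study the function
\begin{equation}\label{eq:master}
\sum_{uv \in E(G)} \delta(uv)\log|x_u-x_v| \;-\; \sum_{v \in V(G)}\sum_{c \in L(v)} \epsilon(v,c)\log|x_v-c|.
\end{equation}
Increasing this function pulls each vertex toward its colors and pushes adjacent vertices apart. Functions of this type are logarithms of the \emph{master functions} used by Aomoto and Varchenko in the theory of hyperplane arrangements; see \cite{Var,OT}. We bound the indices of their critical points as in the Andreotti--Frankel proof of the Lefschetz hyperplane theorem \cite{AF}.

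\subsection{Applications}

Combining Corollary~\ref{corl:spectral} with equivariant topology, we obtain colorings that are equitable on arbitrarily many disjoint sets at once:

\begin{corl}\label{corl:strong}
Let $G$ be a graph, let $q > \kappa(G)$ be a prime power, and let $k \geq q-1$. For every partition of $V(G)$, there is a proper $k$-coloring of $G$ that is equitable on each part.
\end{corl}

Hence Conjecture~\ref{conj:strong} holds whenever $2\Delta+1$ is a prime power. By the Baker--Harman--Pintz theorem \cite{BHP}, consecutive primes near $x$ differ by $O(x^{0.525})$, so $2\Delta + O(\Delta^{0.525})$ colors suffice for all $\Delta$. We also obtain the Engstr\"om--Nor\'en conjecture with the constant $2$:

\begin{corl}\label{corl:Tverberg}
Let $q$ be a prime power and let $G$ be a graph on $(d+1)(q-1)+1$ vertices with $\kappa(G) < q$. Let $F$ be a continuous map from the simplex with vertex set $V(G)$ to $\R^d$. Then there are $q$ pairwise disjoint independent sets in $G$ whose faces have a common point in their images under $F$.
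\end{corl}

We do not prove Conjecture~\ref{conj:strong} in full. The restriction to prime powers is absent from Theorems~\ref{theo:main} and~\ref{theo:ample} and enters only in Lemma~\ref{lemma:degree}. Our proofs are also nonconstructive, and we do not know whether $(2+o(1))\Delta$ colors suffice for strong colorings in the measurable setting of \cite{BC}.

\subsection{Outline of the paper}

Section~\ref{sec:prelim} lists the topological facts that we use. Theorem~\ref{theo:ample} is proved in Section~\ref{sec:proof}. In \S\ref{subsec:ample} we show that it implies Theorem~\ref{theo:main} and Corollary~\ref{corl:spectral}. In \S\ref{subsec:model} we embed the homology of $\K(G,L)$ into that of an open set $O \subseteq \C^n$. The main step, in \S\ref{subsec:Morse}, treats the configurations in which no moving vertex collides with a neighbor, and the collisions are handled by a dimension count in \S\ref{subsec:finish}. Corollaries~\ref{corl:strong} and~\ref{corl:Tverberg} are derived in Section~\ref{sec:applications}.

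\section{Preliminaries}\label{sec:prelim}

\subsubsection*{Notation}
Coefficients are in $\Z$ unless stated otherwise, and we identify a simplicial complex with its geometric realization. For $t \geq 0$, let $\log^+ t \defeq \max\{\log t, 0\}$ and $\log^- t \defeq \max\{-\log t, 0\}$.

\subsubsection*{Cohomology with compact supports}
For a locally compact subset $Z$ of a Euclidean space, $H_c^j(Z)$ denotes its sheaf cohomology with compact supports. We use three standard facts; see \cite{Iversen} or \cite[Chapters II and III]{KS}.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} If $Z' \subseteq Z$ is closed and $H_c^j(Z') = H_c^j(Z\setminus Z') = 0$, then $H_c^j(Z) = 0$.
\item\label{H2} Let $\pi \colon Z \to Y$ be continuous, where $Y$ is a finite union of linear subspaces of real dimension at most $r$. If $H_c^j(\pi^{-1}(y)) = 0$ for all $y \in Y$ and $j > m$, then $H_c^j(Z) = 0$ for all $j > r+m$.
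\item\label{H3} If $U \subseteq \C^m$ is open and $Z$ is closed in $U$, then $H_c^j(Z) \cong H_{2m-j}(U, U\setminus Z)$.
\end{enumerate}
Statement \ref{H1} follows from the long exact sequence of a closed subset, and \ref{H3} is Alexander--Lefschetz duality. Statement \ref{H2} follows from the Leray spectral sequence
\[
H_c^a(Y; R^b\pi_!\Z) \Longrightarrow H_c^{a+b}(Z).
\]
Indeed, the stalk of $R^b\pi_!\Z$ at $y$ is $H_c^b(\pi^{-1}(y))$, and no sheaf on $Y$ has compactly supported cohomology in degrees above $r$.

\subsubsection*{Morse theory}
Our manifolds are not compact, so we need the following form of the main theorem of Morse theory. Its hypothesis implies the Palais--Smale condition.

\begin{theo}[Palais \cite{Palais}]\label{theo:Palais}
Let $U$ be a complete Riemannian manifold and let $h \colon U \to \R$ be a Morse function such that $\|dh\|$ is bounded away from zero outside a compact set. If $a < b$ are regular values of $h$, then, up to homotopy, $\{h \leq b\}$ is obtained from $\{h \leq a\}$ by attaching one $i$-cell for each critical point of index $i$ in $h^{-1}([a,b])$.
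\end{theo}

\section{Proof of the Cohen--Macaulay property}\label{sec:proof}

\subsection{Ample list assignments}\label{subsec:ample}

\begin{lemma}\label{lemma:PD}
If the matrix $M \defeq \operatorname{diag}(|L(v)|) - D_G - A_G$ is positive definite, then $L$ is ample.
\end{lemma}
\begin{proof}
We may assume that $G$ is connected. The off-diagonal entries of $M$ are nonpositive, so the Perron--Frobenius theorem provides an eigenvector $w$ with positive entries for the least eigenvalue of $M$. All entries of $Mw$ are then positive, that is,
\[
|L(v)|\, w_v > \sum_{u \in N_G(v)} (w_u + w_v) \qquad \text{for all } v \in V(G).
\]
Set $\epsilon(v,c) \defeq w_v$ for $c \in L(v)$ and $\delta(uv) \defeq w_u + w_v + \eta$, where $\eta > 0$ is sufficiently small.
\end{proof}

Under the hypothesis of Theorem~\ref{theo:main}, the matrix $M$ has positive diagonal and is strictly diagonally dominant. Under that of Corollary~\ref{corl:spectral}, its least eigenvalue is $q - \kappa(G) > 0$. Both results therefore follow from Theorem~\ref{theo:ample}.

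The link of a vertex $(u,c)$ in $\K(G,L)$ is $\K(G-u, L')$, where $L'$ is obtained from $L$ by deleting $c$ from the lists of the neighbors of $u$.

\begin{lemma}\label{lemma:link}
If $L$ is ample, then all its lists are nonempty, and $L'$ is ample for $G-u$.
\end{lemma}
\begin{proof}
The lists are nonempty by \ref{C2}. Restrict a certificate for $(G,L)$ to $(G-u,L')$. Condition \ref{C1} is preserved. At a neighbor $v$ of $u$, the left-hand side of \ref{C2} drops by $\epsilon(v,c)$ and the right-hand side drops by $\delta(uv)$, which is larger by \ref{C1}. At the other vertices, \ref{C2} is unchanged.
\end{proof}

By induction, every maximal face of $\K(G,L)$ has $n$ elements, and every link is again the complex of an ample list assignment. To prove Theorem~\ref{theo:ample}, it thus suffices to show that
\begin{equation}\label{eq:goal}
\widetilde H_i(\K(G,L)) = 0 \qquad \text{for all } i < n-1
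\end{equation}
whenever $L$ is ample and $n \geq 1$.

\subsection{Captured vertices}\label{subsec:model}

\begin{assum*}[for the rest of \S\ref{sec:proof}]
Fix a graph $G$ with vertex set $V$ of size $n \geq 1$, a list assignment $L$, and a certificate $(\delta,\epsilon)$. Write $\K \defeq \K(G,L)$. Identify the colors with points of $\C$ so that each color $c$ is at distance at least $3$ from the origin and from the segment $[0,c']$ for every color $c' \neq c$. (Large multiples of roots of unity will do.)
\end{assum*}

For $x \in \C^V$, $v \in V$, and $c \in L(v)$, define
\[
\rho_{v,c}(x) \defeq \min\big(\{1\} \cup \{|x_u - c| : u \in N_G(v)\}\big)
\quad\text{and}\quad
\phi_{v,c}(x) \defeq \max\Big\{0,\ \tfrac12\rho_{v,c}(x) - |x_v - c|\Big\}.
\]
We say that $v$ is \textbf{captured by $c$} at $x$ if $\phi_{v,c}(x) > 0$. In that case,
\begin{equation}\label{eq:captured}
|x_v - c| < 1/2 \qquad \text{and} \qquad |x_u - c| > 2|x_v - c| \quad \text{for all } u \in N_G(v).
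\end{equation}
Consequently, a vertex is captured by at most one color, adjacent vertices are never captured by the same color, and a captured vertex never has the same position as a neighbor. In particular, $\{(v,c) : \phi_{v,c}(x) > 0\}$ is a face of $\K$. Let
\[
O \defeq \{x \in \C^V : \text{some vertex is captured at } x\}.
\]
This set is open, because the functions $\phi_{v,c}$ are continuous.

\begin{lemma}\label{lemma:retract}
For every $i$, the group $\widetilde H_i(\K)$ is a direct summand of $\widetilde H_i(O)$.
\end{lemma}
\begin{proof}
Let $r \colon O \to \K$ send $x$ to the point whose barycentric coordinates are proportional to the numbers $\phi_{v,c}(x)$. We construct a right homotopy inverse of $r$. Given a point $t \in \K$ with barycentric coordinates $t_{v,c}$, let $\|t\|_\infty$ be its largest coordinate, and define $s(t) \in \C^V$ by
\[
s(t)_v \defeq \frac{1}{\|t\|_\infty}\sum_{c \in L(v)} t_{v,c}\cdot c.
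\]
The map $s$ is continuous. Let $\sigma$ be the support of $t$. If $\sigma$ colors $v$, then $s(t)_v \in [0,\sigma(v)]$, and otherwise $s(t)_v = 0$. By the placement of the colors,
\begin{equation}\label{eq:far}
|s(t)_v - c| \geq 3 \qquad \text{whenever } (v,c) \notin \sigma.
\end{equation}
Choose $(v,c)$ with $t_{v,c} = \|t\|_\infty$, so that $s(t)_v = c$. Since $\sigma$ is proper, \eqref{eq:far} gives $\rho_{v,c}(s(t)) = 1$. Hence $v$ is captured and $s(t) \in O$. By \eqref{eq:far} again, $r(s(t))$ lies in the closed simplex $\sigma$. The straight-line homotopy therefore joins $r \circ s$ to the identity within $\K$.
\end{proof}

\subsection{Morse theory away from collisions}\label{subsec:Morse}

For $X \subseteq V$, define
\[
Y_X \defeq \{y \in \C^X : \text{each } v \in X \text{ has a neighbor } u \in X \text{ with } y_u = y_v\}.
\]
In this subsection the vertices of $X$ are held fixed at a point of $Y_X$, while the others move.

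\begin{assum*}[for \S\ref{subsec:Morse}]
Fix $X \subsetneq V$ and $y \in Y_X$. Put $W \defeq V \setminus X$ and $m \defeq |W|$, and let $E_W$ be the set of edges with at least one end in $W$. We identify $\C^W$ with the set of all $x \in \C^V$ that agree with $y$ on $X$.
\end{assum*}

By \eqref{eq:captured}, no vertex of $X$ is captured at any point of $\C^W$. Let $\Lambda$ be the following indexed family of nonconstant affine functions on $\C^W$:
\[
x_u - x_v \quad (uv \in E_W) \qquad \text{and} \qquad x_v - c \quad (v \in W,\ c \in L(v)).
\]
Let $U \subseteq \C^W$ be the open set on which none of them vanishes. The following lemma is the core of the proof.

\begin{lemma}\label{lemma:Morse}
We have $H_i(U, U \cap O) = 0$ for all $i < m$.
\end{lemma}
\begin{proof}
Following \eqref{eq:master}, define $f \colon U \to \R$ by
\[
f(x) \defeq \sum_{uv \in E_W} \delta(uv)\log|x_u - x_v| \;-\; \sum_{v \in W}\sum_{c \in L(v)} \epsilon(v,c)\log|x_v - c|.
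\]
Equip $U$ with the Riemannian metric
\[
\|\xi\|_x^2 \defeq \sum_{\lambda \in \Lambda} \left|\frac{d\lambda(\xi)}{\lambda(x)}\right|^2.
\]
As every list is nonempty, the map $x \mapsto (\lambda(x))_{\lambda \in \Lambda}$ embeds $U$ in $(\C\setminus\{0\})^\Lambda$. Its image is the intersection of that space with an affine subspace, so it is closed. Our metric is induced by the complete flat metric on $(\C\setminus\{0\})^\Lambda$, and hence it is complete.

The first two claims compare $O$ with the superlevel sets of $f$.

\begin{claim}\label{claim:bounded}
The function $f$ is bounded above on $U \setminus O$.
\end{claim}
\begin{proof}
Let $x \in U \setminus O$; the implied constants below do not depend on $x$. We write $\log = \log^+ - \log^-$ and treat the two contributions to $f(x)$ separately. We have
\[
\log^+|x_u - x_v| \leq \log^+|x_u| + \log^+|x_v| + O(1) \quad \text{and} \quad \log^+|x_v - c| \geq \log^+|x_v| - O(1).
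\]
The coordinates in $X$ are constant, so the contribution of $\log^+$ is at most
\[
\sum_{v \in W}\bigg(\sum_{u \in N_G(v)}\delta(uv) - \sum_{c \in L(v)}\epsilon(v,c)\bigg)\log^+|x_v| + O(1).
\]
This is bounded above by \ref{C2}. It remains to show that
\begin{equation}\label{eq:minus}
\sum_{v \in W}\sum_{c \in L(v)} \epsilon(v,c)\log^-|x_v - c| \;\leq\; \sum_{uv \in E_W}\delta(uv)\log^-|x_u - x_v| + O(1).
\end{equation}

Call a pair $(v,c)$ with $v \in W$ and $c \in L(v)$ \emph{close} if $|x_v - c| < 1/2$. The other pairs contribute $O(1)$ to the left-hand side, and each vertex belongs to at most one close pair. If $(v,c)$ is close, then $\rho_{v,c}(x) \leq 2|x_v - c| < 1$, because $v$ is not captured. So $v$ has a neighbor $u$ with $|x_u - c| \leq 2|x_v - c|$. Charge $(v,c)$ to one such edge $uv \in E_W$. Since $|x_u - x_v| \leq 3|x_v - c|$, we have
\[
\log^-|x_v - c| \leq \log^-|x_u - x_v| + \log 3.
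\]
If a close pair $(u,c')$ is charged to the same edge, then $|c - c'| \leq |x_u - c| + |x_u - c'| < 3/2$, and so $c' = c$. By \ref{C1}, the total $\epsilon$-weight charged to an edge $e$ is therefore less than $\delta(e)$. This proves \eqref{eq:minus}.
\end{proof}

\begin{claim}\label{claim:push}
There is a homotopy $h_t \colon U \cap O \to U \cap O$, $t \geq 0$, such that $h_0$ is the identity and $f(h_t(x)) \to \infty$ as $t \to \infty$, uniformly for $x$ in any compact subset of $U \cap O$.
\end{claim}
\begin{proof}
Move each captured vertex toward its color by setting
\[
h_t(x)_v \defeq x_v - \sum_{c \in L(v)} \big(1 - e^{-t\phi_{v,c}(x)}\big)(x_v - c).
\]
This is continuous in $(t,x)$, and at most one summand is nonzero. Suppose that $v$ is captured by $c$ at $x$. A neighbor of $v$ moves only if it is captured by a color $c' \neq c$, and then it stays at distance more than $1$ from $c$. Hence $\rho_{v,c}(h_t(x)) = \rho_{v,c}(x)$, and $v$ remains captured by $c$. Moreover, every neighbor $u$ of $v$ satisfies
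\begin{equation}\label{eq:apart}
|h_t(x)_u - h_t(x)_v| \;\geq\; \rho_{v,c}(x) - |x_v - c| \;>\; |x_v - c| \;>\; 0.
\end{equation}
An edge with no captured end does not move, and no vertex reaches a color in its list in finite time. Thus $h_t(x) \in U \cap O$.

Now let $x$ range over a compact set $A \subseteq U \cap O$. The functions $|\lambda|$, $\lambda \in \Lambda$, are bounded away from zero on $A$. By \eqref{eq:apart}, the edge terms of $f(h_t(x))$ are therefore bounded below, uniformly in $t$. If $v$ is captured by $c$, then
\[
-\log|h_t(x)_v - c| = t\phi_{v,c}(x) - \log|x_v - c|.
\]
The remaining terms are bounded below, since no coordinate moves by more than $1/2$. So there is a constant $C_A$ such that
\[
f(h_t(x)) \;\geq\; t\sum_{v \in W}\sum_{c \in L(v)}\epsilon(v,c)\,\phi_{v,c}(x) \;-\; C_A.
\]
The coefficient of $t$ is continuous and positive on $A$, and the claim follows.
\end{proof}

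Next we check that Theorem~\ref{theo:Palais} is applicable.

\begin{claim}\label{claim:PS}
There exist $\gamma > 0$ and a compact set $Q \subseteq U$ such that $\|df\| \geq \gamma$ on $U \setminus Q$.
\end{claim}
\begin{proof}
Otherwise there is a sequence of points $x \in U$ that leaves every compact subset of $U$ and along which $\|df\| \to 0$. Passing to a subsequence, we may assume that each coordinate $x_v$ converges to some $z_v \in \C \cup \{\infty\}$, where $z_v = y_v$ for $v \in X$. The limit point is not in $U$. To reach a contradiction, we exhibit tangent vectors $\xi$ of bounded norm such that $df(\xi)$ tends to a nonzero limit. Note that $d(\log|\lambda|)(\xi) = \operatorname{Re}\big(d\lambda(\xi)/\lambda\big)$.

\smallskip
\noindent\textbf{Case 1:} \emph{The set $H \defeq \{v \in W : z_v = \infty\}$ is nonempty.} Let $\xi_v \defeq x_v$ for $v \in H$ and $\xi_v \defeq 0$ otherwise. If $\lambda \in \Lambda$ involves two vertices of $H$, then $d\lambda(\xi)/\lambda = 1$. If it involves exactly one, this ratio tends to $1$, and if it involves none, the ratio is $0$. Hence $\|\xi\|$ is bounded, and
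\[
df(\xi) \;\longrightarrow\; \sum_{e \,:\, e \cap H \neq \0}\delta(e) \;-\; \sum_{v \in H}\sum_{c \in L(v)}\epsilon(v,c).
\]
Summing \ref{C2} over $v \in H$ shows that this limit is negative.

\smallskip
\noindent\textbf{Case 2:} \emph{All the limits $z_v$ are finite.} Then there is $w \in W$ such that $z \defeq z_w$ either belongs to $L(w)$ or equals $z_u$ for some neighbor $u$ of $w$. Let $H \subseteq V$ be the component containing $w$ in the subgraph induced by $\{v \in V : z_v = z\}$. Let $\xi_v \defeq x_v - z$ for $v \in H$ and $\xi_v \defeq 0$ otherwise. Then $\xi_v = 0$ for $v \in H \cap X$, so $\xi$ is tangent to $\C^W$.

The ratio $d\lambda(\xi)/\lambda$ equals $1$ if $\lambda = x_u - x_v$ with $u$, $v \in H$, and also if $\lambda = x_v - z$ with $v \in H \cap W$ and $z \in L(v)$. Every other $\lambda \in \Lambda$ either involves no vertex of $H$ or has a nonzero limit. Since the coordinates of $\xi$ tend to $0$, the ratio tends to $0$ in both situations. Thus $\|\xi\|$ is bounded, and
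\[
df(\xi) \;\longrightarrow\; \sum_{e \in E_W \,:\, e \subseteq H}\delta(e) \;-\; \sum_{v \in H \cap W}\epsilon(v,z),
\]
where $\epsilon(v,z) = 0$ if $z \notin L(v)$. If $H = \{w\}$, then $z \in L(w)$, and the limit is $-\epsilon(w,z) < 0$. Otherwise, each vertex of $H \cap W$ is an end of an edge that appears in the first sum. Summing \ref{C1} over these edges shows that the limit is positive.
\end{proof}

We now perturb $f$ into a Morse function. Let $\chi$ be a smooth compactly supported function on $U$ that equals $1$ near $Q$. For $\tau > 0$ and $b \in \C^W$, set
\[
g(x) \defeq f(x) + \chi(x)\sum_{v \in W}\big(\tau|x_v|^2 + \operatorname{Re}(b_v x_v)\big).
\]
If $\tau$ and $b$ are small enough, then $\|dg\| \geq \gamma/2$ on $U \setminus Q$, so every critical point of $g$ lies in $Q$. By Sard's theorem, we can also choose $b$ so that all these critical points are nondegenerate.

Let $B$ be the Hessian quadratic form of $g$ at a critical point. Locally, $f$ is the real part of a holomorphic function, and therefore
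\[
B(\xi) + B(\sqrt{-1}\,\xi) = 4\tau\sum_{v \in W}|\xi_v|^2.
\]
So multiplication by $\sqrt{-1}$ takes each subspace on which $B$ is negative definite to one on which it is positive definite. As $B$ is nondegenerate on a space of real dimension $2m$, it has at least $m$ positive eigenvalues. In other words, every critical point of $-g$ has index at least $m$.

Using Claim~\ref{claim:bounded}, choose a number $a$ that exceeds all values of $f$ on $U \setminus O$ and all values of $f$ and $g$ on the support of $\chi$. Then $a$ is a regular value of $g$, and
\[
N \defeq \{g \geq a\} = \{f \geq a\} \subseteq U \cap O.
\]
Theorem~\ref{theo:Palais}, applied to $-g$, gives $H_i(\{g \geq a'\}, N) = 0$ for all $i < m$ and all regular values $a' < a$. Every compact subset of $U$ lies in one of the sets $\{g \geq a'\}$, so
\[
H_i(U,N) = 0 \qquad \text{for all } i < m.
\]
Finally, let $\zeta$ be a singular $i$-chain in $U$ whose boundary lies in $U \cap O$. By Claim~\ref{claim:push}, the cycle $\partial\zeta$ is homologous within $U \cap O$ to a cycle in $N$. After adding to $\zeta$ a chain in $U \cap O$, we may thus assume that $\partial\zeta$ lies in $N$. This shows that the map $H_i(U,N) \to H_i(U, U \cap O)$ is surjective, and Lemma~\ref{lemma:Morse} follows.
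\end{proof}

\subsection{Completing the proof of Theorem~\ref{theo:ample}}\label{subsec:finish}

Let $Z \defeq \C^V \setminus O$. Informally, Lemma~\ref{lemma:Morse} says that each vertex not involved in a collision contributes at most $1$ to the degree of a cohomology class of $Z$. A group of colliding vertices contributes at most $2$, as it has a single complex coordinate. Since each such group contains at least two vertices, the total is at most $n$.

\begin{lemma}\label{lemma:Z}
We have $H_c^j(Z) = 0$ for all $j > n$.
\end{lemma}
\begin{proof}
For $x \in \C^V$, let $X(x)$ be the set of all vertices $v$ that have a neighbor $u$ with $x_u = x_v$. For $X \subseteq V$, put $Z_X \defeq \{x \in Z : X(x) = X\}$. The condition $X(x) \supseteq X$ is closed. Hence, if we list the sets $Z_X$ in order of decreasing $|X|$, the union of each initial segment is closed in $Z$. In particular, each $Z_X$ is locally compact. By \ref{H1}, it suffices to show that $H_c^j(Z_X) = 0$ for all $X \subseteq V$ and $j > n$.

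Fix $X$ and let $m \defeq n - |X|$. Restriction to the coordinates in $X$ defines a map $\pi \colon Z_X \to Y_X$. The set $Y_X$ is a finite union of linear subspaces, each obtained by partitioning $X$ into parts of size at least $2$ and equating the coordinates within every part. These subspaces have real dimension at most $|X|$. By \ref{H2}, it remains to verify that
\begin{equation}\label{eq:fiber}
H_c^j(\pi^{-1}(y)) = 0 \qquad \text{for all } y \in Y_X \text{ and } j > m.
\end{equation}

If $m = 0$, then each fiber has at most one point, and \eqref{eq:fiber} holds. Otherwise, let $W$ and $U$ be as in \S\ref{subsec:Morse}. A point $x \in \C^W$ satisfies $X(x) = X$ exactly when $x_u \neq x_v$ for all $uv \in E_W$. If such a point has $x_v = c$ for some $v \in W$ and $c \in L(v)$, then $\rho_{v,c}(x) > 0$, so $v$ is captured and $x \notin Z$. Therefore $\pi^{-1}(y) = U \setminus O$. By \ref{H3} and Lemma~\ref{lemma:Morse},
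\[
H_c^j(U \setminus O) \cong H_{2m-j}(U, U \cap O) = 0 \qquad \text{for all } j > m. \qedhere
\]
\end{proof}

Since $\C^V$ is contractible, \ref{H3} and Lemma~\ref{lemma:Z} give
\[
\widetilde H_i(O) \cong H_{i+1}(\C^V, O) \cong H_c^{2n-i-1}(Z) = 0 \qquad \text{for all } i < n-1.
\]
Lemma~\ref{lemma:retract} now yields \eqref{eq:goal}. This proves Theorem~\ref{theo:ample}, and with it Theorem~\ref{theo:main} and Corollary~\ref{corl:spectral}.

\section{Strong colorings and Tverberg partitions}\label{sec:applications}

\subsection{An equivariant lemma}

\begin{assum*}[for \S\ref{sec:applications}]
Fix a prime power $q = p^a$. Take the group $\Gamma \defeq (\Z/p\Z)^a$ as the set of colors, so that $\Gamma$ acts on $\K(G,q)$ by translation. Let $R \subseteq \R^\Gamma$ be the representation of $\Gamma$ on the vectors with coordinate sum zero, and let $S(R^m)$ be the unit sphere of $R^m$.
\end{assum*}

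The next lemma is the standard argument behind the topological Tverberg theorem for prime powers, due to \"Ozaydin \cite{Oz} and Volovikov \cite{Vol}.

\begin{lemma}\label{lemma:degree}
Let $m \geq 1$ and $r \defeq m(q-1)$. Let $\K$ be a nonempty $\Gamma$-complex such that $\widetilde H^i(\K;\F_p) = 0$ for all $i < r-1$. Then every equivariant map $\theta \colon \K \to S(R^m)$ induces a nonzero map on $\widetilde H^{r-1}(\,\cdot\,;\F_p)$. In particular, $\theta$ is surjective.
\end{lemma}
\begin{proof}
If $r = 1$, then $\Gamma$ swaps the two points of $S(R^m)$, and the assertion is clear. Let $r \geq 2$, and compare the Serre spectral sequences, with coefficients in $\F_p$, of the Borel constructions of $S(R^m)$ and $\K$.

In the first one, a generator $u$ of $H^{r-1}(S(R^m))$ transgresses to the Euler class $e(R)^m \in H^r(B\Gamma)$. The representation $R$ is a sum of nontrivial irreducible representations. The Euler class of each summand is a nonzero linear form in the standard polynomial subalgebra of $H^*(B\Gamma)$, so $e(R)^m \neq 0$. In the second spectral sequence, $\K$ is connected and rows $1, \ldots, r-2$ vanish, so $E_r^{r,0} = H^r(B\Gamma)$. By naturality, $d_r(\theta^*u) = e(R)^m \neq 0$, and hence $\theta^*u \neq 0$. Finally, a map to a sphere that misses a point is null-homotopic.
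\end{proof}

\subsection{Proof of Corollary~\ref{corl:strong}}

Using $q$ colors for parts of size $q-1$ is an idea from the optimal colored Tverberg theorem of Blagojevi\'c, Matschke, and Ziegler \cite{BMZ} and from its proof via mapping degrees by Vre\'cica and \v{Z}ivaljevi\'c \cite{VZ}.

Suppose first that $k = q-1$ and that all the parts $V_1, \ldots, V_m$ have size $q-1$, so $n = m(q-1)$. For a point $t \in \K(G,q)$ and $1 \leq i \leq m$, define $\omega_i(t) \in \R^\Gamma$ by
\[
\omega_i(t)(c) \defeq \sum_{v \in V_i} t_{v,c}.
\]
Let $\psi(t) \in R^m$ consist of the orthogonal projections of $\omega_1(t), \ldots, \omega_m(t)$ onto $R$. Some $\omega_i(t)$ is nonzero, and it has at most $|V_i| < q$ nonzero coordinates, so it is not constant. Hence $\psi(t) \neq 0$, and $\psi/\|\psi\|$ is an equivariant map to $S(R^m)$. It is surjective by Corollary~\ref{corl:spectral}, the universal coefficient theorem, and Lemma~\ref{lemma:degree}.

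Define $w \in R$ by $w(0) \defeq 1-q$ and $w(c) \defeq 1$ for $c \neq 0$. Choose $t$ such that $\psi(t)$ is a positive multiple of $(w,\ldots,w)$. Then
\[
\omega_i(t)(c) > \omega_i(t)(0) \geq 0 \qquad \text{for all } 1 \leq i \leq m \text{ and } c \neq 0.
\]
So the support of $t$ is a proper partial coloring that uses all $q-1$ nonzero colors on each part. Since $|V_i| = q-1$, it colors every vertex and uses each nonzero color exactly once on each part.

Adding isolated vertices does not change $\kappa(G)$. We have therefore shown that $G$, together with any number of additional isolated vertices, is strongly $(q-1)$-colorable. Fellows \cite{Fellows} proved that every strongly $k$-colorable graph is strongly $(k+1)$-colorable, so the same holds for all $k \geq q-1$.

Now take an arbitrary partition of $V(G)$. Add isolated vertices to each part until its size is divisible by $k$, and split it into sets of size $k$ so that the added vertices lie in a single set. A proper $k$-coloring that is equitable on all these sets restricts to a coloring of $G$ that is equitable on each original part. \qed

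\subsection{Proof of Corollary~\ref{corl:Tverberg}}

For $t \in \K(G,q)$ and $c \in \Gamma$, let $\lambda_c \defeq \sum_v t_{v,c}$. If $\lambda_c > 0$, let $z_c$ be the point of the simplex on $V(G)$ with barycentric coordinates $t_{v,c}/\lambda_c$. Define
\[
\Phi_c(t) \defeq \big(\lambda_c,\ \lambda_c F(z_c)\big) \in \R^{d+1},
\]
with $\Phi_c(t) \defeq 0$ when $\lambda_c = 0$. Subtracting the average over $c$ gives a continuous equivariant map $\psi \colon \K(G,q) \to R^{d+1}$.

Let $r \defeq (d+1)(q-1)$. Since $G$ has $r+1$ vertices, Corollary~\ref{corl:spectral} gives $\widetilde H^i(\K(G,q);\F_p) = 0$ for all $i \leq r-1$. By Lemma~\ref{lemma:degree}, there is no equivariant map from $\K(G,q)$ to $S(R^{d+1})$, so $\psi(t) = 0$ for some $t$. At this point, $\lambda_c = 1/q$ for every color $c$, and all the points $F(z_c)$ coincide. The supports of the points $z_c$ are the color classes of a proper partial coloring, so they are pairwise disjoint independent sets. \qed

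\begin{thebibliography}{BLV\v{Z}94}

\bibitem[ABM05]{ABM} R.~Aharoni, E.~Berger, and R.~Meshulam. \emph{Eigenvalues and homology of flag complexes and vector representations of graphs}, Geom. Funct. Anal. \textbf{15} (2005).

\bibitem[ABZ07]{ABZ} R.~Aharoni, E.~Berger, and R.~Ziv. \emph{Independent systems of representatives in weighted graphs}, Combinatorica \textbf{27} (2007).

\bibitem[Alo92]{Alon} N.~Alon. \emph{The strong chromatic number of a graph}, Random Structures Algorithms \textbf{3} (1992).

\bibitem[AF59]{AF} A.~Andreotti and T.~Frankel. \emph{The Lefschetz theorem on hyperplane sections}, Ann. of Math. \textbf{69} (1959).

\bibitem[BHP01]{BHP} R.C.~Baker, G.~Harman, and J.~Pintz. \emph{The difference between consecutive primes, II}, Proc. London Math. Soc. \textbf{83} (2001).

\bibitem[BC19]{BC} A.~Bernshteyn and C.T.~Conley. \emph{Equitable colorings of Borel graphs}, arXiv:1908.10475 (2019).

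\bibitem[BLV\v{Z}94]{BLVZ} A.~Bj\"orner, L.~Lov\'asz, S.T.~Vre\'cica, and R.T.~\v{Z}ivaljevi\'c. \emph{Chessboard complexes and matching complexes}, J. London Math. Soc. \textbf{49} (1994).

\bibitem[BMZ15]{BMZ} P.V.M.~Blagojevi\'c, B.~Matschke, and G.M.~Ziegler. \emph{Optimal bounds for the colored Tverberg problem}, J. Eur. Math. Soc. \textbf{17} (2015).

\bibitem[CS26]{CS} I.~Choi and K.~Sieniawski. \emph{A proof of the Chen--Lih--Wu conjecture on equitable coloring}, arXiv:2612.18726 (2026).

\bibitem[DeB26]{DeB} L.~DeBiasio. \emph{A shortcut to the Hajnal--Szemer\'edi theorem}, arXiv:2612.15724 (2026).

\bibitem[Eng11]{Eng} A.~Engstr\"om. \emph{A local criterion for Tverberg graphs}, Combinatorica \textbf{31} (2011).

\bibitem[EN14]{EN} A.~Engstr\"om and P.~Nor\'en. \emph{Tverberg's theorem and graph coloring}, Discrete Comput. Geom. \textbf{51} (2014).

\bibitem[Fel90]{Fellows} M.R.~Fellows. \emph{Transversals of vertex partitions in graphs}, SIAM J. Discrete Math. \textbf{3} (1990).

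\bibitem[Gar73]{Garland} H.~Garland. \emph{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. \textbf{97} (1973).

\bibitem[HS70]{HSz} A.~Hajnal and E.~Szemer\'edi. \emph{Proof of a conjecture of P.~Erd\H{o}s}, in: Combinatorial Theory and Its Applications, II, North-Holland, 1970.

\bibitem[Hax04]{Hax1} P.E.~Haxell. \emph{On the strong chromatic number}, Combin. Probab. Comput. \textbf{13} (2004).

\bibitem[Hax08]{Hax2} P.E.~Haxell. \emph{An improved bound for the strong chromatic number}, J. Graph Theory \textbf{58} (2008).

\bibitem[Hel08]{Hell} S.~Hell. \emph{Tverberg's theorem with constraints}, J. Combin. Theory Ser. A \textbf{115} (2008).

\bibitem[Ive86]{Iversen} B.~Iversen. \emph{Cohomology of Sheaves}. Springer, 1986.

\bibitem[KS90]{KS} M.~Kashiwara and P.~Schapira. \emph{Sheaves on Manifolds}. Springer, 1990.

\bibitem[KK08]{KK} H.A.~Kierstead and A.V.~Kostochka. \emph{A short proof of the Hajnal--Szemer\'edi theorem on equitable colouring}, Combin. Probab. Comput. \textbf{17} (2008).

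\bibitem[LS19]{LS} A.~Lo and N.~Sanhueza-Matamala. \emph{An asymptotic bound for the strong chromatic number}, Combin. Probab. Comput. \textbf{28} (2019).

\bibitem[OT95]{OT} P.~Orlik and H.~Terao. \emph{The number of critical points of a product of powers of linear functions}, Invent. Math. \textbf{120} (1995).

\bibitem[\"Oza87]{Oz} M.~\"Ozaydin. \emph{Equivariant maps for the symmetric group}, preprint, 1987.

\bibitem[Pal63]{Palais} R.S.~Palais. \emph{Morse theory on Hilbert manifolds}, Topology \textbf{2} (1963).

\bibitem[Rei76]{Reisner} G.A.~Reisner. \emph{Cohen--Macaulay quotients of polynomial rings}, Adv. Math. \textbf{21} (1976).

\bibitem[SW07]{SW} J.~Shareshian and M.L.~Wachs. \emph{Torsion in the matching complex and chessboard complex}, Adv. Math. \textbf{212} (2007).

\bibitem[Var95]{Var} A.~Varchenko. \emph{Critical points of the product of powers of linear functions and families of bases of singular vectors}, Compositio Math. \textbf{97} (1995).

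\bibitem[Vol96]{Vol} A.Yu.~Volovikov. \emph{On a topological generalization of the Tverberg theorem}, Math. Notes \textbf{59} (1996).

\bibitem[V\v{Z}11]{VZ} S.T.~Vre\'cica and R.T.~\v{Z}ivaljevi\'c. \emph{Chessboard complexes indomitable}, J. Combin. Theory Ser. A \textbf{118} (2011).

\bibitem[Zie94]{Ziegler} G.M.~Ziegler. \emph{Shellability of chessboard complexes}, Israel J. Math. \textbf{87} (1994).

\end{thebibliography}

\end{document}
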